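\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[]{Embedded Surfaces of Constant Mean Curvature: Symmetry in a Half-Space and Convex Hulls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how a properly embedded surface of nonzero constant mean curvature can lie in a half-space of $\R^3$. If it is connected, it is symmetric about a plane parallel to the boundary, and its two halves are graphs of bounded height. Nothing is assumed on its topology, curvature or area growth. The proof uses continuous Steiner symmetrization, with a speed that is slowed down to zero at infinity. It follows that the closed convex hull of a connected properly embedded surface of nonzero constant mean curvature is a ball, a round solid cylinder, a slab or the whole space. In any dimension, we obtain rotational symmetry of such hypersurfaces when the convex hull contains no affine subspace of dimension three.
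\end{abstract}

\maketitle

\section{Introduction}

Surfaces of constant mean curvature describe the equilibrium between surface tension and a difference of pressure. Let $E\subset\R^n$ be an open set whose boundary $M$ is a smooth hypersurface with area measure $\mu$. Then $M$ has constant mean curvature $H>0$ exactly when
\begin{equation}\label{fv}
\int_M\dv_MX\,d\mu=H\int_E\dv X\,dx
\end{equation}
for all smooth compactly supported vector fields $X$. In particular, the area is stationary under deformations that preserve the volume. Throughout, $H$ is the sum of the principal curvatures, and $M$ is connected and properly embedded.

The compact solutions are spheres, by the reflection method of Alexandrov \cite{Al}. The noncompact ones are abundant \cite{Kap}, and one would like to know which restrictions on their position in space force symmetry. For minimal surfaces in $\R^3$ the basic result is the half-space theorem of Hoffman and Meeks \cite{HM}: only planes lie in a half-space. When $H>0$ there are many examples in a half-space, such as the Delaunay unduloids, surfaces with coplanar ends \cite{Kap}, and the doubly periodic surfaces of Lawson and Ritor\'e \cite{La,Ri}. All of these lie in a slab and are symmetric about its middle plane. This leads to two questions. Must a surface in a half-space lie in a slab? Must a surface in a slab have a plane of symmetry?

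Both answers are positive for doubly periodic surfaces, to which Alexandrov's argument applies directly. They are also positive for surfaces of finite topology. Indeed, Meeks \cite{Me} proved that annular ends are cylindrically bounded, and Korevaar, Kusner and Solomon \cite{KKS} adapted the reflection method to such ends by tilting the planes. The latter authors also showed that a surface contained in a solid cylinder is rotationally symmetric. For surfaces of bounded curvature, the work of Meeks and Tinaglia \cite{MT} finds symmetric surfaces among the limits of translates of $M$, which does not give the symmetry of $M$ itself. Ros and Rosenberg \cite{RR} studied surfaces in a slab with the symmetry as a hypothesis. Their maximum principle at infinity and the half-space theorem of Mazet \cite{Ma} compare two disjoint surfaces, and do not cover a surface and its own mirror image. To our knowledge both questions have remained open, even for bounded curvature.

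The obstacle to the reflection method is that the first contact may occur at infinity. A tilted plane does not help, because it cuts a slab in an unbounded set. We use instead the idea of Carrillo, Hittmeir, Volzone and Yao \cite{CHVY}. They proved radial symmetry of stationary states of aggregation-diffusion equations by showing that continuous Steiner symmetrization lowers the energy at first order, which stationarity forbids. They made the deformation admissible by slowing it down where the density is small. The symmetrization goes back to Brock \cite{Br1}, who applied it to elliptic equations in \cite{Br2}. The advantage for us is that one obtains an integral inequality, so no point of contact has to be found.

Our first main result, Theorem \ref{thm:half}, answers both questions positively with no further assumption. The proof has two parts. In Section 2 we slide the vertical chords of $E$ upwards, with a speed that vanishes for high chords and for distant ones. Stationarity bounds the gain of area by the Dirichlet energy of the horizontal cut-off. Symmetry follows whenever this energy can be made small, much as in the Liouville theorem of Berestycki, Caffarelli and Nirenberg \cite{BCN}.

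In Section 3 we construct the cut-off functions. This is delicate, because arbitrarily many thin layers of $E$ could lie over the same point. We use a barrier modelled on the superharmonic functions of Collin, Kusner, Meeks and Rosenberg \cite{CKMR} for minimal surfaces. For $H>0$ the right-hand side of \eqref{fv} is far too large for their argument. We compensate it by a second use of the chords, now taken orthogonal to the curved barrier, see Proposition \ref{prop:flux}.

Section 4 contains our second main result, Theorem \ref{thm:hull}. It classifies the convex hull of $M$ in $\R^n$ whenever that hull contains no affine subspace of dimension three. This covers every surface in $\R^3$ whose hull is not the whole space, and it extends the theorem of \cite{KKS} on solid cylinders in all dimensions. The dimension restriction comes from the cut-off functions, and we do not know what happens in a half-space of $\R^4$. Embeddedness cannot be dropped, as Wente's tori show \cite{We}.

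\section{Reflection symmetry under a capacity condition}

From now on $n\ge3$, and $M\subset\R^n$ is a connected, properly embedded, smooth hypersurface without boundary, of nonzero constant mean curvature. It is real analytic and it separates $\R^n$ into two components. We call $E$ the component for which the mean curvature $H$, computed with the outer normal $\nu$, is positive.

\begin{lemma}\label{lem:side}
$E$ is contained in the closed convex hull of $M$.
\end{lemma}

\begin{proof}
Otherwise $E$ contains a half-space, hence a ball of radius $R>(n-1)/H$. Translate this ball until it first touches $M$. At the point of contact $H\le(n-1)/R$, a contradiction.
\end{proof}

We write $x=(y,t)\in\R^{n-1}\times\R$, $\pi(x)=y$ and $\nu=(p,\nu_n)$. In this section we assume that $M\subset\{t>0\}$, so that $E\subset\{t>0\}$, and we consider the following condition.
\begin{enumerate}
\item[(P)] For every $\Lambda>0$ there are compactly supported Lipschitz functions $\eta_j:\R^{n-1}\to[0,1]$, converging to $1$ locally uniformly, such that
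\[
\int_{M\cap\{t<\Lambda\}}|\nabla\eta_j(y)|^2\,d\mu\to0 .
\]
\end{enumerate}

\begin{theorem}\label{thm:sym}
Assume that $M\subset\{t>0\}$ satisfies {\rm(P)}. Then $M$ is symmetric about a hyperplane $\{t=c_0\}$, the sets $M\cap\{t>c_0\}$ and $M\cap\{t<c_0\}$ are graphs, and $|t-c_0|\le(n-1)/H$ on $M$.
\end{theorem}

Let us explain the strategy first. Each vertical line meets $E$ in a union of intervals. Continuous Steiner symmetrization translates these intervals and merges them when they collide, so it preserves the volume. We lift an interval with center $c$ over the point $y$ with speed $\eta(y)\varphi(c)$, where $\varphi$ is nonincreasing. The first variation of the area consists of a term containing $\nabla\eta$, a negative term which detects the asymmetry of $E$, and a nonpositive term due to collisions. By stationarity their sum is zero. We will derive the resulting inequality directly from the equation, so the deformed sets need not be constructed.

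\subsection{Some preliminaries about chords}
No vertical line is contained in $M$. Since $M$ is closed and analytic, every vertical line meets it in a locally finite set. Also $\nu_n\not\equiv0$, for otherwise $M$ would be a union of vertical lines. Hence $Z=\{\nu_n=0\}$ is an analytic subset of $M$ of dimension at most $n-2$. The map $\pi$ is proper on $M\cap\{t\le\Lambda\}$, so
\[
\Gamma_\Lambda=\pi\big(Z\cap\{t\le\Lambda\}\big)
\]
is a closed subanalytic set of dimension at most $n-2$. The facts on subanalytic sets that we need are collected in Lemma \ref{lem:sub}.

\begin{definition}
A \emph{chord} over $y$ is a connected component $(z^-,z^+)$ of $\{t:(y,t)\in E\}$. Its \emph{center} is $c=(z^-+z^+)/2\in(0,\infty]$. If the chord is bounded, we denote by $p^\pm$ the horizontal part of $\nu$ at $(y,z^\pm)$, and we set $J=p^--p^+$.
\end{definition}

If $y\notin\Gamma_\Lambda$ and $z^+<\Lambda$, the line is transversal to $M$ at both endpoints. Then $z^\pm$ extend to analytic functions near $y$.

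\begin{lemma}\label{lem:chord}
Near such a point, $\dv J=0$ and $J\cdot\nabla c\ge\frac12|J|^2$. If $J$ vanishes there, then $\nabla c=0$.
\end{lemma}

\begin{proof}
Let $\mathcal A(\xi)=\xi/\sqrt{1+|\xi|^2}$. Then $p^+=-\mathcal A(\nabla z^+)$ and $p^-=\mathcal A(\nabla z^-)$, and the equation reads $\dv p^\pm=H$. With $\xi=\nabla z^+$ and $\xi'=-\nabla z^-$ we have
\[
J=\mathcal A(\xi)-\mathcal A(\xi'),\qquad 2\nabla c=\xi-\xi'.
\]
Thus $J=2Q\nabla c$, where $Q$ is an average of $D\mathcal A$. This matrix is symmetric and $0<Q\le I$, which gives the remaining claims.
\end{proof}

\subsection{Area under continuous Steiner symmetrization}
Fix $\lambda>0$ and let $\varphi(c)=(\lambda-c)_+^2$. A chord with $c<\lambda$ is contained in $(0,2\lambda)$. Fix $\Lambda>2\lambda$ and write $\Gamma=\Gamma_\Lambda$. For $y\notin\Gamma$ define
\[
Y(y)=\sum\varphi(c)\,J,\qquad D(y)=\sum(\lambda-c)\,|J|^2,
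\]
where both sums run over the chords over $y$ with $c<\lambda$. Let $N(y)$ be the number of these chords. The function $N$ is locally bounded on $\R^{n-1}$ by Lemma \ref{lem:sub}, and hence so are $Y$ and $D$.

\begin{proposition}\label{prop:steiner}
For every compactly supported Lipschitz function $\eta\ge0$ on $\R^{n-1}$,
\begin{equation}\label{steiner}
\int\eta\,D\,dy\le\int Y\cdot\nabla\eta\,dy .
\end{equation}
\end{proposition}

\begin{proof}
Outside $\Gamma$ the field $Y$ is $C^1$, and Lemma \ref{lem:chord} gives
\begin{equation}\label{off}
\dv Y=\sum\varphi'(c)\,J\cdot\nabla c\le-D .
\end{equation}
We have to show that $\Gamma$ contributes with the same sign.

\medskip
\noindent\textbf{Step 1:} \emph{The structure over a generic point of $\Gamma$.}
Consider the points where $\Gamma$ is not an analytic hypersurface. Add the projections of those points of $Z\cap\{t\le\Lambda\}$ at which $Z$ is not an $(n-2)$-dimensional analytic manifold immersed by $\pi$. Let $\Gamma_0$ be the closure of the resulting set. It is subanalytic, of dimension at most $n-3$.

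Fix $y_0\in\Gamma\setminus\Gamma_0$. Choose coordinates $(s,\tau)$ near $y_0$ in which $\Gamma=\{\tau=0\}$, and let $\zeta$ be the unit normal to $\Gamma$ at $y_0$ pointing to the side $\tau>0$. Choose $\Lambda'\in(2\lambda,\Lambda)$ with $(y_0,\Lambda')\notin M$. Near $y_0$ we may replace $E$ by $E\cap\{t<\Lambda'\}$, because a chord ending at height $\Lambda'$ has center above $\lambda$. Only finitely many boundary points now lie over $y_0$.

Let $x$ be one of them. If $x\notin Z$, the boundary near $x$ is a single graph over both sides of $\Gamma$. If $x\in Z$, the tangent space at $x$ is vertical and projects onto the tangent space of $\Gamma$, so $\nu(x)=\pm(\zeta,0)$. Near $x$ we can then write $M=\{\tau=g(s,t)\}$ and $Z=\{t=t_*(s)\}$, where $g=0$ on $Z$ and $\partial_tg\neq0$ off $Z$. Depending on the sign of $\partial_tg$ on the two sides of $Z$, either $g(s,\cdot)$ is strictly monotone or it has a strict extremum at $t_*(s)$. This leaves three possibilities for $x$.
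\begin{itemize}
\item A \emph{crossing}: there is one sheet over each side of $\Gamma$, and $E$ lies above both or below both.
\item A \emph{tip}: there are two sheets over one side and none over the other, and $E$ lies between the two sheets.
\item A \emph{gap}: there are two sheets over one side and none over the other, and the complement of $E$ lies between the two sheets.
\end{itemize}
At a gap the outer normal points to the side of the two sheets. We call the gap positive if this side is $\tau>0$, so that $\nu=(\zeta,0)$, and negative otherwise.

In particular, the chords and their normals converge as $y\to y_0$ from either side. Hence $Y$ extends continuously to $\Gamma\setminus\Gamma_0$ from each side. We denote by $Y^\pm$ its limit from $\{\pm\tau>0\}$.

\medskip
\noindent\textbf{Step 2:} \emph{The jump satisfies $(Y^+-Y^-)\cdot\zeta\le0$.}
A chord which shrinks to a tip has $J\to0$ and does not contribute. Every other component of $\{t:(y_0,t)\in\overline E\}$ is an interval $[a,b]$. Its endpoints are crossings, and it may contain gaps. Put $\bar c=(a+b)/2$, and let $q_a,q_b\in[-1,1]$ be the values of $p\cdot\zeta$ at the endpoints.

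If $[a,b]$ contains no positive gap, it contributes $\varphi(\bar c)(q_a-q_b)$ to $Y^+\cdot\zeta$. Suppose that it contains positive gaps at the heights $t_1<\dots<t_k$. The chords on the side $\tau>0$ then converge to $(a,t_1),(t_1,t_2),\dots,(t_k,b)$, and $J\cdot\zeta$ converges to $q_a-1,0,\dots,0,1-q_b$ respectively. As $\varphi$ is nonincreasing, the contribution is
\[
\varphi\Big(\frac{a+t_1}2\Big)(q_a-1)+\varphi\Big(\frac{t_k+b}2\Big)(1-q_b)\le\varphi(\bar c)(q_a-q_b).
\]
Similarly, the contribution to $Y^-\cdot\zeta$ is $\varphi(\bar c)(q_a-q_b)$ if there is no negative gap. If the negative gaps are at the heights $t_1'<\dots<t_l'$, it is
\[
\varphi\Big(\frac{a+t_1'}2\Big)(q_a+1)-\varphi\Big(\frac{t_l'+b}2\Big)(1+q_b)\ge\varphi(\bar c)(q_a-q_b).
\]
Summing over the components proves the claim.

\medskip
\noindent\textbf{Step 3:} \emph{Conclusion.}
Suppose that $\eta$ is supported near $y_0$. Test \eqref{off} with $\eta\,(|\tau|/\eps-1)_+\wedge\eta$ and let $\eps\to0$. We obtain
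\[
\int\eta D\,dy\le\int Y\cdot\nabla\eta\,dy+\int_\Gamma\eta\,(Y^+-Y^-)\cdot\zeta\,d\mathcal H^{n-2},
\]
and the last term is nonpositive. By a partition of unity, \eqref{steiner} holds whenever the support of $\eta$ avoids $\Gamma_0$.

Finally, $\Gamma_0$ is closed and $\mathcal H^{n-2}(\Gamma_0)=0$. So there are Lipschitz functions $0\le\theta_i\le1$ which vanish near $\Gamma_0\cap\operatorname{supp}\eta$, with $\theta_i\to1$ a.e.\ and $\int|\nabla\theta_i|\to0$. We apply \eqref{steiner} to $\theta_i\eta$ and use the local boundedness of $Y$ to pass to the limit.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sym}}
We will use twice the following consequence of (P).

\begin{lemma}\label{lem:liou}
Assume {\rm(P)}. Let $v\ge0$ be a bounded, locally Lipschitz function on $M$ which vanishes for large $t$. If $v$ is smooth and subharmonic on $\{v>0\}$, then $v$ is constant.
\end{lemma}

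\begin{proof}
Test $\Delta_Mv\ge0$ with $\eta_j^2(v-\eps)_+$ and let $\eps\to0$. This gives $\int\eta_j^2|\nabla v|^2\le4\int v^2|\nabla\eta_j|^2$, and the right-hand side tends to zero.
\end{proof}

Denoting by $A$ the second fundamental form of $M$, we have $\Delta_Mt=-H\nu_n$ and $\Delta_M\nu_n=-|A|^2\nu_n$. Therefore the function $G=\frac{H}{n-1}t-\nu_n$, familiar from the height estimates in \cite{Se,Me}, satisfies
\begin{equation}\label{G}
\Delta_MG=\Big(|A|^2-\frac{H^2}{n-1}\Big)\nu_n .
\end{equation}
The factor in parentheses is nonnegative and vanishes only at umbilic points.

\begin{proof}[Proof of Theorem {\rm\ref{thm:sym}}]
Call $y$ \emph{regular} if it belongs to no $\Gamma_\Lambda$. Almost every $y$ is regular. The points of $M$ over regular $y$ are dense in $M$, since $Z$ is nowhere dense and $\pi$ is a local diffeomorphism off $Z$.

We first show that there is a bounded chord over some regular $y$. If not, all points of $M$ over regular $y$ are lower endpoints, so $\nu_n\le0$ on $M$. Then $G$ is superharmonic and $G\ge Ht/(n-1)>0$. Lemma \ref{lem:liou}, applied to $(L-G)_+$ for every $L>0$, shows that $G$ is constant. By \eqref{G}, $M$ is umbilic and hence a sphere. But a sphere has bounded chords.

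Next, fix $\lambda>0$. The Cauchy--Schwarz inequality gives $|Y|^2\le\lambda^3ND$. Using $\eta_j^2$ in \eqref{steiner}, and then the area formula, we find
\[
\int\eta_j^2D\,dy\le4\lambda^3\int N|\nabla\eta_j|^2\,dy\le4\lambda^3\int_{M\cap\{t<2\lambda\}}|\nabla\eta_j|^2\,d\mu\to0 .
\]
Thus $D=0$ a.e., for every $\lambda$. By Lemma \ref{lem:chord}, the center of any bounded chord over a regular point is locally constant, equal to $c_0$ say. Then $M$ and its reflection in $\{t=c_0\}$ have an open piece in common. Both are closed connected analytic hypersurfaces, so they coincide.

The reflection preserves the mean curvature vector, and hence $E$. It follows that $E\subset\{0<t<2c_0\}$, so all chords are bounded. There cannot be two horizontal hyperplanes of symmetry, because $M$ would then be invariant under a vertical translation. Therefore every chord over a regular $y$ has center $c_0$, and there is at most one such chord.

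By density, $\nu_n\le0$ on $M^-=M\cap\{t<c_0\}$. The strong maximum principle for $\Delta_M\nu_n=-|A|^2\nu_n$ improves this to $\nu_n<0$, since $Z$ has empty interior. So $\pi$ is a local diffeomorphism on $M^-$. It is also injective, for otherwise some regular $y$ would have two preimages. Hence $M^-$ is a graph.

Finally, $M$ meets $\{t=c_0\}$ because it is connected, and $\nu_n=0$ there because $E$ is symmetric. Let $v=\big(\frac{H}{n-1}c_0-G\big)_+$ on $M^-$, and $v=0$ elsewhere. By \eqref{G} and Lemma \ref{lem:liou}, $v\equiv0$. This means that $\frac H{n-1}(c_0-t)\le-\nu_n\le1$ on $M^-$.
\end{proof}

\section{Surfaces in a half-space of $\R^3$}

In this section $n=3$, and we show that condition (P) always holds.

\begin{theorem}\label{thm:half}
Let $M\subset\R^3$ be a connected, properly embedded surface of constant mean curvature $H>0$, contained in $\{t>0\}$. Then $M$ satisfies {\rm(P)}. Consequently, $M$ is symmetric about a plane $\{t=c_0\}$, its two halves are graphs, and $|t-c_0|\le2/H$ on $M$.
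\end{theorem}

The sphere shows that the last bound is optimal. To prove (P) we apply \eqref{fv} to a field supported below a slowly descending surface $S$. Two large terms appear: the pressure acting on $S\cap E$, and the tension acting along $S\cap M$. We first show that the tension dominates, up to an error that does not depend on the number of sheets of $M$.

\subsection{A flux inequality across curved surfaces}
The idea is to consider, at each point of $S\cap E$, the distance to the nearer endpoint of the chord orthogonal to $S$. When $S$ is a plane, this function is a supersolution of the equation of constant mean curvature graphs, for the same reasons as in Proposition \ref{prop:steiner}. When $S$ is curved, reflection across $S$ is not an isometry. We correct this by eroding $E$ by a variable amount, in the spirit of the sup-convolutions of Caffarelli \cite{Ca}.

\begin{proposition}\label{prop:flux}
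For every $K\ge1$ there are $\kappa_0,C>0$ with the following property. Let $S\subset\R^3$ be a smooth surface with unit normal $e$ and second fundamental form $A_S$. Let $\kappa:S\to(0,\kappa_0]$ be smooth, with
\[
|A_S|+|\nabla A_S|+|\nabla\kappa|+|\nabla^2\kappa|\le K\kappa .
\]
Assume that $S$ is transversal to $M$, that $U=S\cap E$ has compact closure in $S$, and that no segment $\{q+\sigma e(q):|\sigma|\le K\}$, $q\in U$, is contained in $E$. Then for every Lipschitz function $\omega\ge0$ on $S$,
\begin{equation}\label{flux}
H\int_U\omega\le\int_{\partial U}\omega\,|\nu_S|+\int_U\big(|\nabla\omega|+C\kappa\,\omega\big),
\end{equation}
where $\nu_S$ is the component of $\nu$ tangent to $S$.
\end{proposition}

\begin{proof}
In this proof all constants depend only on $K$, unless stated otherwise. Let $\Psi(q,\sigma)=q+\sigma e(q)$ for $|\sigma|\le2K$. For small $\kappa_0$ this is a local diffeomorphism. The pull-back of the Euclidean metric differs from the product metric of $S\times\R$ by $O(\kappa|\sigma|)$, and their connections differ by $O(\kappa)$.

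Let $d$ be the signed distance to $M$, positive in $E$, and set $\psi(v)=v_+^2/\eps$. For $q\in U$ define
\[
w(q,\sigma)=d(\Psi(q,\sigma))-\kappa(q)\sigma^2,\qquad
u_\eps(q)=\min_{|\sigma|\le2K}\big\{|\sigma|+\psi(w(q,\sigma))\big\}.
\]
We also let $u(q)=\min\{|\sigma|:w(q,\sigma)\le0\}$, so that $u_\eps\le u\le K$. The function $d$ is smooth near $M$ and locally semiconcave in $E$. Hence $\psi\circ w$ is locally semiconcave, and so is $u_\eps$. Put
\[
P_\eps=-\frac{\nabla u_\eps}{\sqrt{1+|\nabla u_\eps|^2}} .
\]

\noindent\textbf{Step 1:} \emph{If $U'\Subset U$ is open and $\eps$ is small, then $\dv P_\eps\ge H-C\kappa$ a.e.\ in $U'$.}
Let $q_0\in U'$ be a point where $u_\eps$ has a second order expansion, and let $\sigma_0$ be a minimizer for $q_0$. We have $|\sigma_0|\le K$. For small $\eps$, uniformly in $U'$, we also have $\sigma_0\ne0$, since otherwise $d(q_0)^2\le K\eps$. Changing the sign of $e$ if necessary, assume $\sigma_0>0$. Then $w(q_0,\sigma_0)>0$, for otherwise a slightly smaller $\sigma$ would give a smaller value.

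Near $z=\Psi(q_0,\sigma_0)$ we regard
\[
F=u_\eps(q)-\sigma\qquad\text{and}\qquad\rho=\kappa(q)\sigma^2
\]
as functions on $\R^3$. By the definition of $u_\eps$, we have $\psi(d-\rho)\ge F$ near $z$, with equality at $z$. Write $\kappa=\kappa(q_0)$, $\gamma=\kappa\sigma_0$ and $\delta=d(z)$. Since $\delta>\kappa\sigma_0^2$,
\begin{equation}\label{sizes}
|\nabla\rho(z)|\le C\gamma,\qquad|D^2\rho(z)|\le C\kappa,\qquad\gamma^2/\delta\le\kappa .
\end{equation}
The level set of $F$ through $z$ is a vertical translate of the graph of $u_\eps$. Its mean curvature in the product metric is $h=\dv P_\eps(q_0)$. Let $T=\nabla F(z)^\perp$. Comparing the two metrics, we get
\begin{equation}\label{h}
h=-\frac{\tr\big(\mathsf a\,D^2F|_T\big)}{|\nabla F|}+O(\kappa),
\end{equation}
where the derivatives are Euclidean, and $\mathsf a$ is a positive symmetric matrix on $T$ with $|\mathsf a-I|\le C\gamma$.

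Let $x\in M$ be a point nearest to $z$. The principal curvatures of $M$ at $x$ are at most $1/\delta$. Given $\alpha>0$, take a small piece of surface through $x$, lying outside $E$, whose principal curvatures $k_1,k_2$ at $x$ are those of $M$ decreased by $\alpha$. The distance $\tilde d$ to this piece is smooth near $z$, and $\tilde d\ge d$ with equality at $z$. Its Hessian $B=D^2\tilde d(z)$ has the eigenvalue $0$ in the direction $\nabla\tilde d$, and the eigenvalues $b_i=-k_i/(1-\delta k_i)$ in the orthogonal plane.

The function $\psi(\tilde d-\rho)-F$ has a local minimum at $z$. Therefore, at $z$,
\[
\nabla F=\psi'\,(\nabla\tilde d-\nabla\rho),\qquad D^2F|_T\le\psi'\,(B-D^2\rho)|_T ,
\]
with $\psi'>0$. By \eqref{sizes}, $|\nabla\tilde d-\nabla\rho|=1+O(\gamma)$, and $T$ makes an angle $O(\gamma)$ with $\nabla\tilde d^\perp$. Inserting this into \eqref{h} gives
\[
h\ge\sum_{i=1}^2\big(-b_i-C\gamma|b_i|\big)-C\kappa .
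\]
Now
\[
-b_i=k_i+\frac{\delta b_i^2}{1-\delta b_i},\qquad0<1-\delta b_i\le1+\delta|b_i| .
\]
If $\delta|b_i|\ge1$, the last fraction is at least $|b_i|/2$, which exceeds $C\gamma|b_i|$ for small $\kappa_0$. If $\delta|b_i|<1$, it is at least $\delta b_i^2/2$, and by \eqref{sizes}
\[
\frac{\delta b_i^2}2-C\gamma|b_i|\ge-\frac{C^2\gamma^2}{2\delta}\ge-\frac{C^2}2\kappa .
\]
In both cases we conclude that $h\ge H-2\alpha-C\kappa$. Letting $\alpha\to0$ proves the claim.

\medskip
\noindent\textbf{Step 2:} \emph{Passage to the limit.}
By Lemma \ref{lem:semi}, the inequality of Step 1 holds in the sense of distributions. Let $P$ be a weak-$*$ limit of $P_\eps$ along a sequence $\eps\to0$. Then
\begin{equation}\label{P}
|P|\le1,\qquad\dv P\ge H-C\kappa\quad\text{in }\mathcal D'(U).
\end{equation}
We claim that for every $\bar q\in\partial U$,
\begin{equation}\label{trace}
\operatorname*{ess\,lim\,sup}_{q\to\bar q}|P(q)|\le|\nu_S(\bar q)| .
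\end{equation}
If $\nu\cdot e=0$ at $\bar q$, the right-hand side equals $1$ and there is nothing to prove. Otherwise $u(q)\to0$ as $q\to\bar q$. Every minimizer for $q$ satisfies $|\sigma|\le u(q)$, so $(q,\sigma)$ is close to $(\bar q,0)$, where $w$ is smooth. For $q$ in a compact subset of $U$ and small $\eps$, the first order conditions read $\nabla u_\eps=\psi'\nabla_qw$ and $\psi'|\partial_\sigma w|=1$. Thus, almost everywhere,
\[
|P_\eps(q)|=\frac{|\nabla_qw|}{\sqrt{|\nabla_qw|^2+(\partial_\sigma w)^2}}(q,\sigma).
\]
The right-hand side is continuous at $(\bar q,0)$, where it equals $|\nu_S(\bar q)|$. This proves \eqref{trace}.

Finally, $\partial U$ is a compact smooth curve. We test \eqref{P} with $\omega\min\{\dist(\cdot,\partial U)/s,1\}$ and let $s\to0$. In view of \eqref{trace}, this yields \eqref{flux}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:half}}
Fix $\Lambda>0$ and write $r=|y|$. Below, constants may depend on $\Lambda$ and $M$, but not on the small parameter $a>0$.

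Let $\ell$ and $k$ be smooth positive radial functions on $\R^2$ such that
\[
\ell=\log\log r,\qquad k=\frac1{r^2\log r}\qquad\text{for }r\ge3 .
\]
Then $\nabla\ell$ is bounded. The derivatives of $\ell$ of orders $2$ and $3$, and those of $k$ up to order $3$, are bounded by $Ck$. Moreover,
\begin{equation}\label{intk}
\int_{\{\ell\le L\}}k\,dy\le C(1+L)\qquad\text{for all }L>0 .
\end{equation}
For $r\ge3$ we also have
\[
\Delta\ell=-|\nabla\ell|^2=-\frac k{\log r},\qquad D^2\ell\ge-2kI,\qquad r|\nabla k|+r^2|D^2k|\le Ck .
\]

On the slab $-1<t<\Lambda+4$ define the barrier
\[
f(y,t)=t+a\big(\ell(y)-2k(y)t^2\big).
\]
We take $a$ so small that $2akt^2\le1$ and $|\nabla f-e_3|\le1/4$. Note that $|D^2f|+|D^3f|\le Cak$. Let $\tr_MD^2f=\Delta f-D^2f(\nu,\nu)$. Since $|p|^2=1-\nu_3^2$, for $r\ge3$ we get
\[
\frac1a\tr_MD^2f\le-\frac k{\log r}+2k|p|^2-4k|p|^2+\frac{Ck|p|}r+\frac{Ck}{r^2}\le-\frac k{\log r}+\frac{Ck}{r^2}.
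\]
Hence there is $r_0$, independent of $a$, such that
\begin{equation}\label{super}
\tr_MD^2f\le-\frac a2|\nabla\ell|^2\qquad\text{on }M\cap\{r\ge r_0,\ t<\Lambda+4\}.
\end{equation}

Choose a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,\Lambda+1]$ and $\chi=0$ on $[\Lambda+2,\infty)$. Let $X=-\chi(f)\nabla f$, extended by zero for $t\ge\Lambda+4$. On $\overline E$ this field is smooth and supported in the compact set $\{t\le\Lambda+3,\ a\ell\le\Lambda+3\}$, so it is admissible in \eqref{fv}. We have
\[
\dv_MX=-\chi'(f)|\nabla^Mf|^2-\chi(f)\tr_MD^2f,\qquad
\dv X=-\chi'(f)|\nabla f|^2-\chi(f)\Delta f .
\]
Let $S_\tau=\{f=\tau\}$ and $U_\tau=S_\tau\cap E$. On $M\cap S_\tau$ we have $|\nabla^Mf|=|\nabla f||\nu_{S_\tau}|$. Applying the coarea formula on $M$ and on $E$, we turn \eqref{fv} into
\begin{equation}\label{balance}
\begin{split}
-\int_M\chi(f)\tr_MD^2f\,d\mu={}&-H\int_E\chi(f)\Delta f\,dx\\
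&+\int_{\Lambda+1}^{\Lambda+2}|\chi'(\tau)|\Big(H\int_{U_\tau}|\nabla f|-\int_{\partial U_\tau}|\nabla f||\nu_{S_\tau}|\Big)d\tau .
\end{split}
\end{equation}

We claim that the right-hand side is bounded independently of $a$. By \eqref{intk}, the first term is at most $Ca\int_{\{a\ell\le\Lambda+3\}}k\,dy\le C$.

For the second term, Sard's theorem shows that $S_\tau$ is transversal to $M$ for almost every $\tau$. The surface $S_\tau$ is a graph with bounded slope, and $U_\tau\subset\{0<t\le\Lambda+3,\ a\ell\le\Lambda+3\}$ has compact closure in it. The normal $e=\nabla f/|\nabla f|$ satisfies $e\cdot e_3\ge1/2$. Thus for $q\in U_\tau$ the point $q-2(\Lambda+4)e(q)$ lies in $\{t<0\}$, outside $E$. The bounds on $D^2f$ and $D^3f$ now show that Proposition \ref{prop:flux} applies for small $a$, with $\kappa=ak$ and with $K$ independent of $a$. Taking $\omega=|\nabla f|$, whose gradient is at most $Cak$, we bound the expression in parentheses by $C\int_{U_\tau}ak\le C$. The claim follows.

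We turn to the left-hand side of \eqref{balance}. The part of $M$ in $\{r\le r_0,\ t\le\Lambda+4\}$ is compact and contributes $O(a)$. Elsewhere we use \eqref{super}, and we note that $\chi(f)=1$ on $M\cap\{t<\Lambda,\ a\ell\le1\}$. We arrive at
\[
a\int_{M\cap\{t<\Lambda,\ a\ell\le1\}}|\nabla\ell|^2\,d\mu\le C .
\]
The functions $\eta_a=(1-a\ell)_+$ have compact support and converge to $1$ locally uniformly as $a\to0$. By the last estimate,
\[
\int_{M\cap\{t<\Lambda\}}|\nabla\eta_a|^2\,d\mu\le Ca\to0 .
\]
This is (P), and the other assertions follow from Theorem \ref{thm:sym}. \qed

\section{Convex hulls}

We return to arbitrary $n\ge3$, and denote by $\mathcal C$ the closed convex hull of $M$.

\begin{theorem}\label{thm:hull}
Assume that $\mathcal C$ contains no affine subspace of dimension three. Then, after a rigid motion,
\[
\mathcal C=\R^k\times\overline B{}^{\,n-k}_R\qquad\text{with }k\in\{0,1,2\}\text{ and }R\le\frac{n-1}H,
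\]
and $M$ is invariant under the orthogonal group of $\R^{n-k}$. If $k=0$, then $M$ is a sphere. If $k=1$, it is a round cylinder or a Delaunay unduloid.
\end{theorem}

Every closed convex set splits as $\R^k\times\mathcal K$, where $\mathcal K\subset\R^{n-k}$ contains no line. We write $x=(x',z)$ accordingly. When $n-k\ge2$, there is room for a strictly concave barrier, and (P) is much easier to verify than in Section 3.

\begin{lemma}\label{lem:area}
Assume that $\mathcal C=\R^k\times\mathcal K$ with $k\le2$ and $n-k\ge2$. Let $t$ be the last coordinate of $z$. If $t>0$ on $\mathcal K$, and $\mathcal K\cap\{t\le\Lambda\}$ is compact for every $\Lambda$, then {\rm(P)} holds.
\end{lemma}

\begin{proof}
Fix $\Lambda$, and choose $\eps>0$ with $\eps|z|^2\le1$ on $\mathcal K\cap\{t\le\Lambda+4\}$. For large $L$ let
\[
f=t-\eps|z|^2+|x'|^2/L^2 .
\]
Then $\tr_MD^2f\le-2\eps(n-k-1)+2k/L^2\le-\eps$.

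With $\chi$ as in Section 3, take $X=-\chi(f)\nabla f$ for $t<\Lambda+4$, and $X=0$ above. By Lemma \ref{lem:side}, $\overline E\subset\mathcal C$. So on $\overline E$ the field $X$ vanishes for $t\ge\Lambda+3$, and it is supported in a compact set of volume at most $CL^k$. There $|\dv X|\le C$, while $\dv_MX\ge\eps\chi(f)$ on $M\cap\{t<\Lambda+4\}$. Now \eqref{fv} gives
\[
\mu\big(M\cap\{t\le\Lambda,\ |x'|\le L\}\big)\le CL^k\le CL^2 .
\]
Let $\eta_j(y)$ be equal to $1$ for $|y|\le j$, to $2-\log|y|/\log j$ for $j\le|y|\le j^2$, and to $0$ beyond. Summing over dyadic annuli, we see that the integral in (P) is at most $C/\log j$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm:hull}}]
By assumption $k\le2$. If $n-k=1$, then $n=3$ and $M$ lies in a half-space, so Theorem \ref{thm:half} gives the result.

Let $n-k\ge2$. Since $\mathcal K$ contains no line, there is a unit vector $e\in\R^{n-k}$ such that all the sets $\mathcal K\cap\{z\cdot e\le\Lambda\}$ are compact. After a rigid motion, Lemma \ref{lem:area} and Theorem \ref{thm:sym} show that $z\cdot e$ is bounded on $M$. Hence $\mathcal K$ is compact.

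The same argument now applies to every unit vector $e\in\R^{n-k}$. It yields a hyperplane of symmetry of $M$ orthogonal to $e$, from which $M$ is at distance at most $(n-1)/H$. Each of these hyperplanes is also one of symmetry for $\mathcal K$, so it contains the circumcenter of $\mathcal K$. The corresponding reflections generate the orthogonal group of $\R^{n-k}$ about that point. Therefore $\mathcal K$ is a ball, of radius at most $(n-1)/H$.

If $k=0$, then $M$ is a sphere. If $k=1$, then $M$ is a noncompact embedded hypersurface of revolution, and we conclude by Delaunay's classification, see \cite{HY} for $n>3$.
\end{proof}

In $\R^3$ the hypothesis of Theorem \ref{thm:hull} only excludes $\mathcal C=\R^3$. We therefore obtain a complete list.

\begin{corollary}\label{cor:hull}
Let $M\subset\R^3$ be a connected, properly embedded surface of constant mean curvature $H>0$. Exactly one of the following holds.
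\begin{enumerate}
\item[(a)] $\mathcal C$ is a ball, and $M$ is a sphere.
\item[(b)] $\mathcal C$ is a round solid cylinder, and $M$ is a cylinder or an unduloid.
\item[(c)] $\mathcal C$ is a slab of width at most $4/H$, and $M$ is a symmetric bigraph over its middle plane.
\item[(d)] $\mathcal C=\R^3$.
\end{enumerate}
\end{corollary}

\begin{remark}
All four cases occur. The doubly periodic surfaces of \cite{La,Ri} give (c), and triply periodic surfaces give (d). The corollary shows that $\mathcal C$ is never a half-space, and that spheres, cylinders and unduloids are the only such surfaces in a wedge of angle less than $\pi$. It also shows that the existence of a plane of symmetry, assumed in \cite{RR} for surfaces in a slab, is automatic.
\end{remark}

\section*{Appendix}
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

For the following facts we refer to \cite{BM}.

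\begin{lemma}\label{lem:sub}
Subanalytic sets are stable under finite unions and intersections, complements, closures and proper analytic maps. Closures and proper analytic images do not increase the dimension. Let $V$ be subanalytic, of dimension at most $j$. Then:
\begin{enumerate}
\item[(a)] $\mathcal H^{j+1}(V)=0$.
\item[(b)] The points of $V$ near which it is not an analytic manifold of dimension $j$ form a subanalytic set of dimension at most $j-1$.
\item[(c)] Let $\pi$ be an analytic map which is proper on $\overline V$. The critical values of $\pi$ on the $j$-dimensional regular part of $V$, that is, the images of the points where its rank is less than $j$, form a subanalytic set of dimension at most $j-1$.
\item[(d)] For such a map $\pi$, the number of connected components of the fibers of $\pi|_V$ is locally bounded.
\end{enumerate}
\end{lemma}

The second lemma is standard, and we include its short proof.

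\begin{lemma}\label{lem:semi}
Let $u$ be locally semiconcave on a Riemannian surface, and let $h$ be continuous. If
\[
-\dv\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)\ge h
\]
holds almost everywhere, in the sense of second order expansions, then it holds in the sense of distributions.
\end{lemma}

\begin{proof}
In a chart the operator has the form $-a^{ij}(q,\nabla u)\partial_{ij}u+b(q,\nabla u)$, with continuous coefficients and $(a^{ij})\ge0$. The mollifications $u_s$ have locally bounded gradients, and their Hessians are locally bounded above. Hence the operator applied to $u_s$ is locally bounded below, uniformly in $s$. Almost everywhere, the first and second derivatives of $u_s$ converge to those of $u$. We multiply by a nonnegative test function, integrate by parts, and apply Fatou's lemma.
\end{proof}

\end{document}
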